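# Beyond the √n barrier: minimax accuracy assessment in sparse regression with unknown covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $k$-sparse linear regression with an unknown Gaussian design covariance. The loss of an estimator, the noise variance and a single coefficient can be estimated up to a bias of order $k\log p/n$. This was known to be optimal only for $k\le p^{\gamma}$ with $\gamma<1/2$. We determine the minimax exponents for all $p=n^a$ and $k=n^b$ with $0<b<1<a$. For the loss, the noise variance and a coefficient in the doubly sparse model, $k/n$ must be replaced by
$$\min\Big\{\frac kn,\ \frac{\sqrt p}{n}+\frac{k^{3/2}\sqrt p}{n^2}\Big\}.$$
The upper bound holds for all $p\ge n$. When $p\asymp n$, it gives root-$n$ inference for sparsity up to $n^{2/3}/\log n$, instead of $\sqrt n/\log n$. For a coefficient without sparsity of the corresponding precision column, we show that $k/n$ remains optimal throughout the range $0<b<1<a$.

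## 1. Introduction

We observe $n$ independent copies of $(x,y)$, where $x\sim N(0,\Sigma)$ in $\mathbb R^p$ and $y=x^\top\beta+\sigma z$, with $z\sim N(0,1)$ independent of $x$. All of $\beta,\Sigma,\sigma$ are unknown. Fix $M>1$ and define
$$\Theta(k)=\{\|\beta\|_0\le k,\ M^{-1}I\preceq\Sigma\preceq MI,\ 0<\sigma\le M\},$$
$$\Theta_2(k)=\Theta(k)\cap\{\text{the first column of }\Sigma^{-1}\text{ has at most }k\text{ nonzero entries}\}.$$
The first class is that of Cai and Guo [4]. The second is the doubly sparse model of the debiased Lasso [14, 17].

For a target $T$, which may depend on the data, define the minimax error
$$\mathcal R(T,\Theta)=\inf\Big\{\rho:\ \text{some estimator }\hat T\text{ has }\sup_\Theta \mathbb P(|\hat T-T|>\rho)\le \tfrac14\Big\}.$$

Call $\hat\beta$ *rate-optimal* if $\|\hat\beta-\beta\|^2\le Ck\log p/n$ with probability tending to one, uniformly on $\Theta(k)$. When $k\log p\le cn$, the scaled Lasso satisfies this with the bound $C\sigma^2k\log p/n$ [13, 4]. Apart from standard Gaussian calculations and concentration inequalities, this is the only external result we use.

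### Previous results

**The loss.** Cai and Guo [4] showed that the minimax error for estimating $\|\hat\beta-\beta\|^2$ is $k\log p/n$. This is the order of the loss itself, so they call loss estimation impossible.

**The noise variance.** The scaled Lasso attains $n^{-1/2}+k\log p/n$ [13]. Verzelen and Gassiat [15] proved a matching lower bound.

**A coefficient.** Debiasing attains $n^{-1/2}+k\log p/n$ [3, 8, 14, 17]. Later work replaces $k$ by the smaller of the sparsities of $\beta$ and of the precision column [2, 9], which gives no gain on $\Theta_2(k)$. Lower bounds are in [2, 3, 9].

All these lower bounds match the upper bounds only when $k\le p^\gamma$ with $\gamma<1/2$. The recent work [16] uses the same condition. For $k>\sqrt p$ the lower bounds stop at $\sqrt p/n$. For the noise variance, this rate was attained when $\Sigma$ is known or can be estimated in operator norm [6, 15].

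Without sparsity, consistent variance estimation is impossible for $p\ge n^{1+\varepsilon}$ [15] and possible for $p\asymp n$ [10]. Lu [11] found the exact dense rate for a coefficient when $p/n$ stays in a compact subset of $(1,\infty)$. It is slower than root-$n$. To my knowledge, the minimax rates for $\sqrt p<k<n$ were open for all three targets.

### New results

Put
$$\psi(k)=\min\Big\{\frac kn,\ \frac{\sqrt p}{n}\Big(1+\frac{k^{3/2}}n\Big)\Big\}.$$

**Theorem 1 (upper bounds).** Fix $\alpha\in(0,1)$. There are $c,C$ depending only on $M,\alpha$ with the following property. If $p\ge n\ge C$ and $k\log p\le cn$, there are estimators for which each bound below holds with probability at least $1-\alpha$.

(a) On $\Theta(k)$, $\ |\hat\sigma^2-\sigma^2|\le C\sigma^2\{n^{-1/2}+\psi(k\log p)\}$.

(b) On $\Theta_2(k)$, $\ |\check\beta_1-\beta_1|\le C\{n^{-1/2}+\psi(k\log p)\}$.

(c) Let $\hat\beta$ be any estimator computed from half of the sample, and let $L=\|\hat\beta-\beta\|^2$. On $\Theta(k)$,
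$$|\hat L-L|\le C\frac{\sqrt p}{n}\big(\sigma^2+\sqrt{k\log p}\;L\big).$$

If $\hat\beta$ in (c) is rate-optimal, it follows that one of the estimators $\hat L$ and $0$ has error $O_P(\psi(k\log p))$.

**Theorem 2 (lower bounds).** Fix $\varepsilon,\eta>0$. Suppose $n^{1+\varepsilon}\le p\le n^{1/\varepsilon}$ and $n^\varepsilon\le k\le n$. For all large $n$:

(a) $\mathcal R(\sigma^2,\Theta(k))\ge n^{-\eta}\{n^{-1/2}+\psi(k)\}$.

(b) $\mathcal R(\beta_1,\Theta_2(k))\ge n^{-\eta}\{n^{-1/2}+\psi(k)\}$.

(c) $\mathcal R(\|\hat\beta-\beta\|^2,\Theta(k))\ge n^{-\eta}\psi(k)$ for every rate-optimal $\hat\beta$, including those that use the whole sample.

(d) $\mathcal R(\beta_1,\Theta(k))\ge n^{-\eta}\{n^{-1/2}+k/n\}$.

Part (d) matches the known upper bound [3, 8]. So all four minimax exponents are determined for $p=n^a$, $k=n^b$, $0<b<1<a$. The same exponents govern the expected length of honest 95% confidence intervals, since the midpoint of such an interval is an estimator.

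For $1<a<4/3$, the rate for $\sigma^2$ on $\Theta(k)$ and for $\beta_1$ on $\Theta_2(k)$ has five phases.

| Sparsity | Minimax error, up to $n^{o(1)}$ |
|---|---|
| $k\le\sqrt n$ | $n^{-1/2}$ |
| $\sqrt n\le k\le\sqrt p$ | $k/n$ |
| $\sqrt p\le k\le n^{2/3}$ | $\sqrt p/n$ |
| $n^{2/3}\le k\le n^2/p$ | $k^{3/2}\sqrt p/n^2$ |
| $n^2/p\le k<n$ | $k/n$ |

For $a\ge4/3$, the rate is $n^{-1/2}+k/n$ throughout. We note three consequences.

1. **The impossibility theorem of [4] does not extend to all sparsities.** At the level of exponents, the loss can be estimated to smaller order than $k/n$ exactly when $\sqrt p\ll k\ll n^2/p$.

2. **Root-$n$ inference does not require $k\lesssim\sqrt n$.** When $p\asymp n$, Theorem 1 gives root-$n$ intervals for $\sigma^2$, and for $\beta_1$ on $\Theta_2(k)$, whenever $k\lesssim n^{2/3}/\log n$. For $b>2/3$, the error is at least $n^{-1/2+(3b-2)/2-o(1)}$, however close $a$ is to 1.

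3. **Knowing $\Sigma$ matters only above $n^{2/3}$.** For estimating $\sigma^2$, an unknown covariance does not change the exponent when $k\le n^{2/3}$.

The results have three limits. The bounds match only up to $n^{o(1)}$. The lower bounds do not cover bounded $p/n$. The estimator uses $k$ and solves a convex program of exponential size, and I make no claim about polynomial-time estimation.

### Methods and credit

The estimator is a quadratic form in residuals, with weights chosen to minimize the worst bias over sparse directions. Choosing weights by optimization and certifying them with an oracle solution is an idea of Javanmard and Montanari [8] for linear estimators. Optimized quadratic weights appear in EigenPrism [7]. Our oracle is related to Dicker's statistic [6].

The lower bound compares two mixtures that are both far from pure noise. It uses spectral moment matching, as in [10, 15]. It also uses the fact that a sparse distribution can imitate added Gaussian noise, as in [5], and information percolation [1, 12]. The new ingredients are an indistinguishability theorem for matched noncommutative moments (Proposition 5) and a way to make the resulting priors exactly sparse (Proposition 7).

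Throughout, $\|\cdot\|$ is the Euclidean or operator norm.

## 2. Proof of Theorem 1

Let $\mathcal L$ be a family of at most $e^m$ subspaces of $\mathbb R^p$, each of dimension at most $m$. For symmetric $A$, let $\|A\|_{\mathcal L}$ be the supremum of $|v^\top Av|$ over unit vectors in these subspaces.

For $(B,t)=(0,1)$ or $(I,0)$, consider the program
$$\text{minimize }\ J(W)=\sqrt n\,\|W\|+m^{-1/2}\|X^\top WX-B\|_{\mathcal L}\quad\text{over symmetric }W\text{ with }\operatorname{tr}W=t.\tag{1}$$
Here $X$ is the $n\times p$ design matrix and $W$ is $n\times n$. The program does not involve $\Sigma$ or the responses.

**Lemma 3.** If $1\le m\le n\le p$ and $n$ is even, the minimum in (1) is at most $C\sqrt p/n$ with probability at least $1-\alpha$.

*Proof.* Split $X$ into halves $X_1,X_2$, with sample covariances $\hat\Sigma_1,\hat\Sigma_2$. For a fixed symmetric $A$ of bounded norm, put
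$$W_A=\frac2{n^2}\begin{pmatrix}0&X_1AX_2^\top\\X_2AX_1^\top&0\end{pmatrix}.$$
Then $\operatorname{tr}W_A=0$ and $v^\top X^\top W_AXv=v^\top\hat\Sigma_1A\hat\Sigma_2v$.

The matrix $AX_2^\top$ has rank at most $n/2$ and norm $O_P(\sqrt p)$. Conditioning on it gives $\|X_1AX_2^\top\|=O_P(\sqrt{np})$. Hence $\sqrt n\|W_A\|=O_P(\sqrt p/n)$.

Fix a unit vector $v$. Regressing the columns of $X_i$ on $X_iv$ gives
$$\hat\Sigma_iv=a_i\Sigma v+b_ih_i,\qquad a_i\sim\frac{\chi^2_{n/2}}{n/2},\qquad b_i=\frac{2\|X_iv\|}n.$$
Here $h_1,h_2$ are independent centered Gaussian vectors with covariance at most $\Sigma$, and they are independent of the $a_i,b_i$. For any fixed $C'$, with probability at least $1-e^{-C'm}$,
$$|a_i-1|\lesssim\sqrt{m/n},\quad b_i\lesssim n^{-1/2},\quad |h_i^\top A\Sigma v|\lesssim\sqrt m,\quad |h_1^\top Ah_2|\lesssim\sqrt{mp}.$$
Take a union bound over $1/4$-nets of the unit spheres of the subspaces. These contain at most $(9e)^m$ points in total. We obtain
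$$\|X^\top W_AX-\Sigma A\Sigma\|_{\mathcal L}+\|X^\top X/n-\Sigma\|_{\mathcal L}\lesssim\sqrt{m/n}+\sqrt{mp}/n\lesssim\sqrt{mp}/n.$$
For $(B,t)=(I,0)$, use the feasible point $W_{\Sigma^{-2}}$. For $(B,t)=(0,1)$, use $I/n-W_{\Sigma^{-1}}$. ∎

Compute $\hat\beta$ on the first half of the sample and condition on it. Let $(X,Y)$ be the second half, discarding one observation if needed to make its size even. Take
$$\mathcal L=\{\operatorname{span}(\hat\beta)+\mathbb R^S:\ |S|=k\},\qquad m=k\log p+1.$$
Then $\delta=\beta-\hat\beta$ lies in a member of $\mathcal L$. Let $W$ solve (1), and let $R=Y-X\hat\beta=X\delta+\sigma z$. We have
$$R^\top WR-(t\sigma^2+\delta^\top B\delta)=\delta^\top(X^\top WX-B)\delta+2\sigma z^\top WX\delta+\sigma^2(z^\top Wz-\operatorname{tr}W).\tag{2}$$

The first term is at most $\sqrt m\,J(W)\|\delta\|^2$ in absolute value. Given $X$, the other two terms are centered. Their standard deviations are at most $2\sigma\|W\|\|X\delta\|$ and $\sqrt2\sigma^2J(W)$. Since $\|X\delta\|=O_P(\sqrt n\|\delta\|)$, Lemma 3 shows that (2) is
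$$O_P\Big(\frac{\sqrt p}n\big(\sigma^2+\sqrt m\|\delta\|^2\big)\Big),$$
uniformly in the parameters.

**Part (c).** Take $(B,t)=(I,0)$ and $\hat L=R^\top WR$.

**Part (a).** Take $(B,t)=(0,1)$, and let $\hat\beta$ be the scaled Lasso. This gives the second expression in $\psi(k\log p)$. The mean squared residual has error $O_P(\sigma^2(n^{-1/2}+k\log p/n))$, which gives the first. Use whichever estimator has the smaller bound. By scale equivariance, (a) holds for all $\sigma>0$.

**Part (b).** Let $v_0=\operatorname{Var}(x_1\mid x_{-1})\in[M^{-1},M]$. On $\Theta_2(k)$, the regression of $x_1$ on $x_{-1}$ is $k$-sparse. The regression of $y+ux_1$ on $x_{-1}$ is $2k$-sparse, with noise variance
$$v(u)=\sigma^2+(\beta_1+u)^2v_0.$$
Compute the scaled Lasso $\tilde\beta$ on half of the data. Then $|\tilde\beta_1-\beta_1|\le C$ with high probability, and
$$\beta_1=\tilde\beta_1+\frac{v(1-\tilde\beta_1)-v(-1-\tilde\beta_1)}{4v_0}.$$
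Estimate these three bounded variances on the other half using (a), truncating the estimate of $v_0$ below at $M^{-1}$. This proves Theorem 1. ∎

*Remark.* Suppose $p\asymp n$ and $k\log p=o(n^{2/3})$, and take $\hat\sigma^2=R^\top WR$. The first two terms of (2) are $o_P(\sigma^2n^{-1/2})$. Also $\|W\|=O_P(1/n)$, while $\operatorname{tr}W=1$ forces $\|W\|_F\ge n^{-1/2}$. Lindeberg's theorem therefore gives the pivot
$$\frac{\hat\sigma^2-\sigma^2}{\sqrt2\,\hat\sigma^2\|W\|_F}\Rightarrow N(0,1).$$

## 3. Conventions for the lower bounds

We work along an arbitrary sequence $(n,p,k)$ as in Theorem 2. Set
$$\ell=\log n,\qquad \tau=n^{-\min(\varepsilon,\eta)/20},\qquad \theta^2=\tau^2\min\Big\{1,\frac{\sqrt{kp}}n\Big\},\qquad r^2=\frac{\tau^2k}n.$$
Constants may depend on $M,\varepsilon,\eta$. An event is *negligible* if its probability is $O(n^{-A})$ for every $A$. Our random covariance matrices are positive definite outside negligible events, and on those events the data may be defined arbitrarily.

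We use the standard two-prior argument. Suppose that priors $h=0,1$ satisfy the following conditions.

- Each gives mass $1-o(1)$ to the parameter class.
- The two laws of the data are at total variation distance $o(1)$.
- Under prior $h$, we have $T=S+t_h+o_P(\Delta)$, where $S$ is a statistic and $|t_1-t_0|\ge\Delta$.

Then $\mathcal R(T,\Theta)\ge\Delta/3$ for large $n$. Otherwise, thresholding $\hat T-S$ would give a test with total error at most $1/2+o(1)$.

It suffices to construct priors with sparsity at most $2k+1$, because replacing $k$ by $\lfloor k/3\rfloor$ changes only constants.

Section 4 gives a criterion for two models with sparse and dense latent directions to be indistinguishable. Section 5 constructs such a pair and then removes the dense part of the regression vector.

## 4. An indistinguishability theorem

### Networks of hidden signs

Consider a finite loopless multigraph on $V\cup\{o\}$. Let $s_v$, $v\in V$, be independent uniform signs, and let $s_o=1$. On each edge $e=uv$, we observe $Y_e=\mu_es_us_v+N(0,1)$, with independent noises. Define $A_{uv}=\sum_{e=uv}\mu_e^2$ for $u,v\in V$.

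**Lemma 4.** Suppose $a=\|A\|_F\le1/2$. Let $\mathcal D$ be a set of edges within $V$ whose endpoints are at distance at least $d$ from every neighbor of $o$. Let $P$ be the law of $Y$, and let $P^\circ$ be its law when $\mu_e$ is set to zero on $\mathcal D$. Then
$$\mathrm{KL}(P\|P^\circ)\le3a^2+|V|^2a^d.$$

*Proof.* We first prove the information-percolation inequality of [1, 12]. Open each edge independently with probability $\min(1,\mu_e^2)$. For any subset $Y'$ of the observations, the inequality states that
$$\mathbb E\big[\mathbb E(s_us_v\mid Y')^2\big]\le\mathbb P(u\text{ and }v\text{ are joined by an open path}).\tag{3}$$

Let $f,g$ be the densities of $N(\pm\mu,1)$. Let $s$ be a sign with $\mathbb P(s=1)=\pi$, and let $Y=\mu s+N(0,1)$. With $\zeta\sim N(0,1)$,
$$\frac{\operatorname{Var}\mathbb E(s\mid Y)}{\operatorname{Var}s}=\int\frac{\pi(1-\pi)(f-g)^2}{\pi f+(1-\pi)g}\le\int\frac{(f-g)^2}{2(f+g)}=e^{-\mu^2/2}\,\mathbb E\frac{\sinh^2\mu\zeta}{\cosh\mu\zeta}\le\mu^2.$$
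For the first inequality, average the integrand with its reflection and use
$$(\pi f+(1-\pi)g)((1-\pi)f+\pi g)\ge\pi(1-\pi)(f+g)^2.$$
For the last, use $|\tanh x|\le|x|$.

Now fix one edge and condition on all other observations. The conditional mean of $s_us_v$, given also the sign product on this edge, is affine in that product. So the left side of (3) does not decrease if we replace $Y_e$ by an observation that reveals the product exactly when $e$ is open. After replacing every edge, the conditional mean is zero unless $u$ and $v$ are connected. This proves (3).

Next, reveal the edges outside $\mathcal D$, and then those in $\mathcal D$ one at a time. For $e=uv\in\mathcal D$, let $m_e$ be the conditional mean of $s_us_v$ given the earlier observations. The conditional $\chi^2$-divergence of $Y_e$ from $N(0,1)$ is
$$\cosh\mu_e^2-1+m_e^2\sinh\mu_e^2\le\mu_e^4+2\mu_e^2m_e^2.$$
An open path from $u$ to $v$ either avoids $o$ or reaches a neighbor of $o$. By (3) and a union bound over paths,
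$$\mathbb Em_e^2\le\sum_{j\ge1}(A^j)_{uv}+\sum_{j\ge d}(A^j\mathbf 1)_u\le\sum_{j\ge1}(A^j)_{uv}+2|V|^{1/2}a^d.$$
The chain rule now gives
$$\mathrm{KL}(P\|P^\circ)\le a^2+\sum_{j\ge2}\operatorname{tr}A^j+2|V|^{1/2}a^d\,\mathbf 1^\top A\mathbf 1\le3a^2+|V|^2a^d.\qquad∎$$

### Matching moments of words

Let $E=E_s\oplus E_d$ be a Euclidean space of fixed dimension, and let $\Pi$ be the orthogonal projection onto $E_s$. Let $U:E\to\mathbb R^p$ be a random matrix with independent rows
$$U_j=\big(I_j\zeta_j/\sqrt k,\ \zeta_j'/\sqrt p\big).$$
Here $I_j\sim\mathrm{Bernoulli}(k/p)$, and $\zeta_j,\zeta'_j$ are standard Gaussian in $E_s,E_d$, all independent. Thus $U$ maps $E_s$ to sparse vectors and $E_d$ to dense vectors.

For symmetric $K$ and $c\in E$, let $\mathsf P(K,c)$ be the following law of the data. Draw $U$, and then draw $n$ independent pairs
$$y\sim N(0,1),\qquad x=y\,Uc+N(0,I+UKU^\top).$$
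Call $K$ *admissible* if, for a constant $C_0$,
$$\Pi K\Pi=0,\qquad\|K\Pi\|\le C_0\theta,\qquad -C_0\theta I\preceq K\preceq I.$$
A *word* is a product, possibly empty, of copies of $K$ and $\Pi$. Its *degree* is the number of copies of $K$.

**Proposition 5.** Suppose $n/\tau^4\le p\le n^{1/\varepsilon}$. There is an integer $D$, depending only on $\varepsilon,\eta$, with the following property. If $K$ is admissible and $c_0^\top\Gamma c_0=c_1^\top\Gamma c_1$ for every word $\Gamma$ of degree at most $D$, then
$$\mathrm{TV}(\mathsf P(K,c_0),\mathsf P(K,c_1))\to0.$$

*Proof.* Choose a fixed integer $m$ with $p^2\tau^{m/2-1}\to0$, and put $D=2m+1$.

**Step 1: move the difference to deep levels.** For $l\le m$, let $V_l^h$ be the span of the vectors $\Gamma c_h$ over words of degree at most $l$. These spaces are $\Pi$-invariant, and $KV_l^h\subset V_{l+1}^h$ for $l<m$.

By the moment assumption, $\Gamma c_0\mapsto\Gamma c_1$ defines an isometry $V_m^0\to V_m^1$. It commutes with $\Pi$ and preserves the bilinear form of $K$. Extend it, separately on $E_s$ and $E_d$, to an orthogonal map $O$ commuting with $\Pi$.

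The matrix $UO$ has the same law as $U$. So the two laws are $\mathsf P(K_h,c)$, where
$$c=c_0,\qquad K_0=K,\qquad K_1=O^\top KO.$$

Let $P_0,\dots,P_{m+1}$ be the projections onto the *levels*
$$V_0^0,\quad V_1^0\ominus V_0^0,\quad\dots,\quad V_m^0\ominus V_{m-1}^0,\quad (V_m^0)^\perp.$$
They commute with $\Pi$, and $c$ lies in level 0. Both $K_h$ are admissible and block tridiagonal. Their blocks agree when both levels are at most $m$.

**Step 2: a latent representation.** Put $N=m+2$ and
$$G_h=K_h\Pi-C_0\theta(I-\Pi),\qquad B_h=K_h-G_h-G_h^\top-2N\sum_lG_hP_lU^\top UP_lG_h^\top.$$
The matrix $G_h$ has range in $E_d$ and norm $O(\theta)$. Also,
$$K_h-G_h-G_h^\top=(I-\Pi)(K_h+2C_0\theta I)(I-\Pi).$$
Outside a negligible event, $\|UP_l\|\le2$ for all $l$. The last sum in $B_h$ is then $O(\theta^2)$. So $B_h$ vanishes on $E_s$ and is bounded and positive definite on $E_d$.

Let $B_h=F_hF_h^\top$ be its Cholesky factorization on $E_d$, in an orthonormal basis ordered by level. The matrix $B_h$ has block bandwidth two, and hence so does $F_h$. The blocks of $G_h$, $B_h$ and $F_h$ with both levels below $m$ do not depend on $h$.

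Given $U$, we may generate $x$ as
$$x=y\,Uc+UF_h\varphi+\frac1{\sqrt{2N}}\sum_l\big(I+2N\,UG_hP_lU^\top\big)z_l+\frac z{\sqrt2},$$
where $\varphi,z_l,z$ are independent standard Gaussian vectors. Expanding the covariance given $y$ yields exactly $I+UK_hU^\top$. Stacking the observations as rows gives
$$X=Y(Uc)^\top+\Phi F_h^\top U^\top+\sqrt{2N}\sum_lZ_lUP_lG_h^\top U^\top+\frac1{\sqrt{2N}}\sum_lZ_l+\frac Z{\sqrt2}.\tag{4}$$

**Step 3: reduce to hidden signs.** Reveal $Y$, all the $Z_l$, and $S=\{j:I_j=1\}$. Also reveal each vector $P_lU_j$ and $P_l\varphi_i$ up to an independent uniform sign. This is possible because, given $S$, these vectors are independent and symmetric.

The law of the revealed variables does not depend on $h$. They determine $F_h$, because $P_lU^\top UP_l$ does not involve the signs. Outside a negligible event, $|S|\le2k$ and, for all $i,j$,
$$\|U_j\|\lesssim\ell/\sqrt k,\qquad\|(I-\Pi)U_j\|\lesssim\ell/\sqrt p,\qquad\|\varphi_i\|\lesssim\ell.$$
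Moreover, $\|Z_l\|\lesssim\sqrt p$, and the submatrix of $Z_l$ with columns in $S$ has norm $O(\sqrt n)$.

Split the second and third terms of (4) according to pairs of levels. Split the third term further according to whether the column of $Z_l$ is in $S$. Then $X$ is the sum of a known matrix, Gaussian noise, and a bounded number of terms $QH$. Each $Q$ is known and does not depend on $h$. Each entry of $H$ is a known number times a product of at most two hidden signs.

Give each term an equal share $\kappa_0$ of the noise variance. If $\|Q\|\le b$, then $QH$ plus its noise can be generated from $bH/\sqrt{\kappa_0}$ plus standard Gaussian noise. Indeed, multiply by $\sqrt{\kappa_0}Q/b$ and add independent columns with law $N(0,\kappa_0(I-QQ^\top/b^2))$.

Thus the data are a randomized function, the same under both hypotheses, of a network as in Lemma 4, possibly with loops. The first term of (4) joins $o$ to vertices of level 0. The other edges are as follows.

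| Source | Number of edges | Size of $\mu_e$ | $\sum\mu_e^4$ |
|---|---|---|---|
| Second term | $O(np)$ | $O(\ell^2/\sqrt p)$ | $O(\ell^8n/p)$ |
| Third term, columns in $S$ | $O(kp)$ | $O(\ell^2\theta\sqrt{n/(kp)})$ | $O(\ell^8\theta^4n^2/(kp))$ |
| Third term, other columns | $O(p^2)$ | $O(\ell^2\theta/\sqrt p)$ | $O(\ell^8\theta^4)$ |

These bounds use that $F_h$ and $G_h$ have range in $E_d$. Each entry in the last column is $O(\ell^8\tau^4)$. Edge multiplicities are bounded, so $a\lesssim\ell^4\tau^2$, and hence $a\le\tau$ for large $n$.

Loops arise only from diagonal entries in the third term, and they do not involve the signs. They satisfy $\sum\mu_e^2=O(\ell^4\theta^2)=o(1)$. So we may set their means to zero at a total variation cost of $o(1)$.

Let $\mathcal D$ consist of the edges with an endpoint of level at least $m$. Outside $\mathcal D$, the strengths $\mu_e$ are the same under both hypotheses. Each edge changes the level by at most two, so Lemma 4 applies with $d\ge m/2-1$ and $|V|=O(p)$. Both networks are therefore within $o(1)$ of the same law $P^\circ$. ∎

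## 5. The least favorable priors

### Two models with matching moments

Let $\kappa=\min(M-1,1)/16$. Let $(t_\alpha,\lambda_\alpha)$ range over the product of $\theta^2\{1,\dots,D+3\}$ with a fixed set of $D+3$ points in $[1,1+\kappa]$.

For a polynomial $P=\sum P_{ij}t^i\lambda^j$ of degree at most $D+2$ in each variable, define
$$\mathcal T(P)=P_{00}-P_{10}+P_{11}.$$
Lagrange interpolation gives bounded weights $a_\alpha$ with $\sum_\alpha a_\alpha P(t_\alpha,\lambda_\alpha)=\theta^2\mathcal T(P)$. Set $\gamma_{\alpha,1}=\sqrt{(a_\alpha)_+}$ and $\gamma_{\alpha,0}=\sqrt{(a_\alpha)_-}$. Taking $P=1$ gives
$$\sum_\alpha\gamma_{\alpha,1}^2-\sum_\alpha\gamma_{\alpha,0}^2=\theta^2.\tag{5}$$

Let $E_s$ have orthonormal basis $b_0,(b_\alpha)$, and let $E_d$ have orthonormal basis $(e_\alpha),(f_\alpha)$. Let $\Lambda$ be a large constant, chosen below. Define $K$ by $Kb_0=0$ and by letting $I+K$ act on each block $\operatorname{span}(e_\alpha,b_\alpha,f_\alpha)$ as
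$$T=\begin{pmatrix}1&0&\sqrt t\\0&1&\Lambda\sqrt t\\\sqrt t&\Lambda\sqrt t&\lambda\end{pmatrix},\qquad(t,\lambda)=(t_\alpha,\lambda_\alpha).$$
This $K$ is admissible. Put
$$d_h=\Lambda b_0+\sum_\alpha\gamma_{\alpha,h}e_\alpha,\qquad c_h=r(I+K)d_h.$$

We check the hypothesis of Proposition 5. For a word $\Gamma$ of degree at most $D$, let $P_\Gamma=e^\top T\Gamma Te$, computed in one block. It is even in $\sqrt t$, so it is a polynomial in $(t,\lambda)$ of degree at most $D+2$ in each variable. Therefore
$$c_1^\top\Gamma c_1-c_0^\top\Gamma c_0=r^2\theta^2\,\mathcal T(P_\Gamma).$$

Suppose first that $\Gamma$ contains $\Pi$, which equals $bb^\top$ on the block. Then $P_\Gamma$ is a product of two $(e,b)$ entries of polynomials in $T$ and $\Pi$. Each entry is even in $\sqrt t$ and vanishes at $t=0$. So $t^2$ divides $P_\Gamma$, and $\mathcal T(P_\Gamma)=0$.

Otherwise, $P_\Gamma$ is a linear combination of the polynomials
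$$e^\top T^je=1+t\sum_{i=0}^{j-2}(j-1-i)\lambda^i+O(t^2),\qquad j\ge2.$$
On each of these, $\mathcal T$ equals $1-(j-1)+(j-2)=0$. Hence
$$\mathrm{TV}(\mathsf P(K,c_0),\mathsf P(K,c_1))\to0.\tag{6}$$

Fix $h$ and suppress it from the notation. Put $v=Ud_h$, $u_\alpha=U(e_\alpha+\Lambda b_\alpha)$ and $w_\alpha=Uf_\alpha$. The model becomes
$$\begin{gathered}x=yg+N(0,\Sigma_0),\qquad g=r\Big(v+\sum_\alpha\sqrt{t_\alpha}\,\gamma_\alpha w_\alpha\Big),\\\Sigma_0=I+\sum_\alpha\Big[\sqrt{t_\alpha}\,(u_\alpha w_\alpha^\top+w_\alpha u_\alpha^\top)+(\lambda_\alpha-1)w_\alpha w_\alpha^\top\Big].\end{gathered}\tag{7}$$
The matrix $W=(w_\alpha)$ has independent $N(0,1/p)$ entries. It is independent of the i.i.d. rows $\xi_j=\sqrt k\,(v_j,(u_{\alpha j})_\alpha)$.

### Making the rows sparse

**Lemma 6.** Fix a dimension and an integer $q$. There are a finite set and a constant $c>0$ with the following property. Every array within $c$ of the standard Gaussian mixed moments of orders $1,\dots,q$ is the moment array of a probability measure on that set.

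*Proof.* The Gaussian moment array is interior to the convex hull of the arrays $(\xi^{\mathbf i})_{1\le|\mathbf i|\le q}$. Otherwise, a supporting hyperplane would give a nonconstant, nonnegative polynomial with Gaussian mean zero. An interior point has a neighborhood contained in the convex hull of finitely many of these arrays. ∎

Fix $q\ge2$ with $\tau^q\le p^{-6}$. Each row has the form
$$\xi_j=\Lambda I_j\zeta+\sqrt{k/p}\;\zeta',$$
where $\zeta$ is standard Gaussian and $\zeta'$ is an independent centered Gaussian vector whose covariance is bounded independently of $\Lambda$.

Let $\mathsf Q$ be the law of $\xi_j$ conditioned on $\|\xi_j\|\le\ell$. This conditioning changes the law and its moments by $O(n^{-A})$ for every $A$. Separating the cases $I_j=0$ and $I_j=1$ gives
$$\mathbb E_{\mathsf Q}(\xi/\Lambda)^{\mathbf i}=\frac kp\big(\mathbb E\zeta^{\mathbf i}+O(1/\Lambda)\big),\qquad1\le|\mathbf i|\le q.$$
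Choose $\Lambda$ large. By Lemma 6, there is a probability measure $\nu$, supported in a fixed bounded set, such that
$$\mathsf Q^{\rm sp}=(1-k/p)\delta_0+(k/p)\nu$$
has the same moments as $\mathsf Q$ up to order $q$.

**Proposition 7.** In model (7), replacing the row law $\mathsf Q$ by $\mathsf Q^{\rm sp}$ changes the law of the data by $o(1)$ in total variation. Under $\mathsf Q^{\rm sp}$, every statistic $s\in\mathbb R^p$ with $\|s\|\le1$ satisfies
$$\mathbb E|s^\top v|\lesssim\sqrt{k/p}.\tag{8}$$

*Proof.* We replace the rows one at a time and show that each replacement costs $O(p^{-3})$. A single row may be detectable when $W$ is known, so $W$ must remain hidden.

**Step 1: split the data.** Fix $j$, and let $\iota$ be the $j$th coordinate vector. Let $u_\alpha^-,v^-$ be $u_\alpha,v$ with coordinate $j$ set to zero. Condition on $Y$ and on the other rows. Outside a negligible event, $\|Y\|^2\le2n$ and $\|u_\alpha^-\|\le C$. At negligible cost, we also condition $W$ on
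$$\|W\|\le2,\qquad\|W^\top\iota\|\le\ell/\sqrt p,\qquad\|W^\top u_\alpha^-\|\le\ell/\sqrt p\ \text{ for all }\alpha.$$

Given $W$ and $\xi_j$, the matrix $X-rY(v^-)^\top$ is a sum of independent matrices whose $i$th rows have the following laws:

1. $N\big(0,\ \tfrac12I+\sum_\alpha(\lambda_\alpha-1)w_\alpha w_\alpha^\top\big)$;
2. $N\big(0,\ \kappa_0I+\sqrt{t_\alpha}(u_\alpha^-w_\alpha^\top+w_\alpha (u_\alpha^-)^{\top})\big)$, one matrix for each $\alpha$;
3. $N\big(y_ir\sum_\alpha\sqrt{t_\alpha}\gamma_\alpha w_\alpha,\ \kappa_0I\big)$;
4. $N\big(0,\ \kappa_0I+\iota a^\top+a\iota^\top\big)$, where $a=\sum_\alpha\sqrt{t_\alpha}\,u_{\alpha j}w_\alpha$;
5. $N(y_irv_j\iota,\ \kappa_0I)$.

The constant $\kappa_0$ is chosen so that the multiples of $I$ sum to $I$. We reveal all these matrices. Only pieces 4 and 5 depend on $\xi_j$.

We take likelihood ratios with respect to the corresponding isotropic noise. After rescaling the noise to unit variance, we have two standard formulas for their inner products. For mean matrices $H,\tilde H$, the inner product is $\exp\langle H,\tilde H\rangle$. For covariances $I+\Delta$ and $I+\tilde\Delta$ with $\|\Delta\|,\|\tilde\Delta\|<1$, it is $\det(I-\Delta\tilde\Delta)^{-n/2}$.

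If $e$ is a unit vector, $\Delta=ea^\top+ae^\top$ and $\tilde\Delta=e\tilde a^\top+\tilde ae^\top$, a $2\times2$ calculation gives
$$\det(I-\Delta\tilde\Delta)=(1-\rho-\rho')^2-4\rho\rho',\qquad\rho=a^\top\tilde a,\quad\rho'=(e^\top a)(e^\top\tilde a).\tag{9}$$

**Step 2: posterior draws of $W$ have small overlap.** For two values $W,\tilde W$, put $R=\|W^\top\tilde W\|$. Let $R_0=\sqrt{k/p}$. By the formulas above, the inner product of the likelihood ratios of pieces 1–3 satisfies
$$\mathcal H(W,\tilde W)\le C\exp\{Cn(R^2+\theta^2R)\}.$$
For piece 1 we used $8\kappa\le1/2$. For piece 2 we used $n|\rho'|\lesssim n\theta^2\ell^2/p=o(1)$.

We have $n\le\tau^4p$ and $n\theta^2\le\tau^2pR_0$. Hence $\mathcal H\le C\exp(C\tau^2pR^2)$ when $R>R_0$. For independent prior draws, $\mathbb P(R>t)\le Ce^{-cpt^2}$.

Let $\mathcal G$ be the event that the marginal likelihood ratio of pieces 1–3 is at least $p^{-3}$. Then $\mathbb P(\mathcal G^c)\le p^{-3}$. Write $\langle\cdot\rangle$ for the average over two independent posterior draws $W,\tilde W$ given pieces 1–3. By Bayes' formula, for every $\phi\ge0$,
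$$\mathbb E[1_{\mathcal G}\langle\phi\rangle]\le p^3\,\mathbb E_{\rm prior\otimes prior}[\mathcal H\phi].$$
On $\{R>R_0\}$ we have $R/R_0\le pR^2/k$. Since $pR_0^2=k$, it follows that
$$\mathbb E\big[1_{\mathcal G}\langle e^{CR/R_0}1_{R>R_0}\rangle\big]\lesssim p^3e^{-ck}.\tag{10}$$

**Step 3: use the matched moments.** Let $F(\xi,\tilde\xi)$ be the inner product of the likelihood ratios of pieces 4–5 at $(W,\xi)$ and $(\tilde W,\tilde\xi)$. By (9),
$$F=\big[(1-\rho-\rho')^2-4\rho\rho'\big]^{-n/2}e^{\rho''},$$
where $\rho,\rho',\rho''$ are bilinear in $(\xi,\tilde\xi)$. Since $\|\xi\|,\|\tilde\xi\|\le\ell$ and $n\theta^2/k\le\tau^2/R_0$,
$$n|\rho|+n|\rho'|+|\rho''|\lesssim\tau^2\ell^2(1+R/R_0).$$
Also $|\rho|+|\rho'|=o(1)$ uniformly. Thus $F\le e^{CR/R_0}$ when $R>R_0$.

When $R\le R_0$, the function $z\mapsto F(z\xi,\tilde\xi)$ is analytic and bounded by a constant on the complex disc $|z|\le1/\tau$. By Cauchy's estimates, $F$ is within $O(\tau^q)$ of a polynomial of degree at most $q$ in $\xi$.

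Put $\Psi=\iint F\,d(\mathsf Q-\mathsf Q^{\rm sp})\,d(\mathsf Q-\mathsf Q^{\rm sp})$. The polynomial integrates to zero, so
$$|\Psi|\lesssim\tau^q+e^{CR/R_0}1_{R>R_0}.$$
Given pieces 1–3, the two conditional likelihood ratios of pieces 4–5 have squared $L^2$ distance $\langle\Psi\rangle$. By (10), replacing row $j$ costs at most
$$O(p^{-3})+C(\tau^q+p^3e^{-ck})^{1/2}=O(p^{-3}).$$
Summing over $j$ proves the first claim.

**Step 4: proof of (8).** Under $\mathsf Q^{\rm sp}$, let $I_j$ indicate that row $j$ is drawn from $\nu$. If $I_j=0$, pieces 4–5 are pure noise. The conditional likelihood ratio for $I_j=1$ has second moment $\langle\iint F\,d\nu\,d\nu\rangle$. By Step 3 and (10), its expectation on $\mathcal G$ is bounded. The Cauchy–Schwarz inequality gives
$$\mathbb E(|s_j|\mid I_j=1)\lesssim\mathbb E(s_j^2\mid I_j=0)^{1/2}+p^{-3}\lesssim(\mathbb Es_j^2)^{1/2}+p^{-3}.$$
Since $|v_j|\lesssim I_j/\sqrt k$,
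$$\mathbb E|s^\top v|\lesssim\frac{\sqrt k}p\sum_j\big\{(\mathbb Es_j^2)^{1/2}+p^{-3}\big\}\lesssim\sqrt{k/p}.\qquad∎$$

## 6. Proof of Theorem 2

The terms $n^{-1/2}$ follow from the usual two-point argument with $\Sigma=I$, perturbing $\sigma^2$ or $\beta_1$.

### Parts (a) and (c)

For $k\le\sqrt p$ we have $\psi(k)=k/n$. For $k>\sqrt p$,
$$\psi(k)\le\frac{\sqrt p}n+\frac kn\min\Big\{1,\frac{\sqrt{kp}}n\Big\}=\frac{\sqrt p}n+\tau^{-4}r^2\theta^2.$$
It therefore suffices to obtain two separations: one of order $r^2\theta^2$ when $k\ge\sqrt p$, and one of order $\tau^2\min(k,\sqrt p)/n$ for all $k$.

**The separation $r^2\theta^2$.** Use model (7) with rows drawn from $\mathsf Q^{\rm sp}$. By (6) and Proposition 7, the laws of the data for $h=0,1$ are at distance $o(1)$. With probability tending to one, $v$ is $2k$-sparse. The matched second moments and Chebyshev's inequality give
$$\|v\|^2=\Lambda^2+\sum_\alpha\gamma_\alpha^2+O_P(k^{-1/2}),\qquad u_\alpha^\top v=\gamma_\alpha+O_P(k^{-1/2}),\qquad w_\alpha^\top v=O_P(p^{-1/2}).$$

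Hence $g^*=r\Sigma_0v$ satisfies $\|g^*-g\|=O_P(r/\sqrt k)=O_P(\tau/\sqrt n)$. Replace $g$ by $g^*$. Given the latent variables, the Kullback–Leibler cost is $O_P(\tau^2)$. So the joint law of the latent variables and the data changes by $o(1)$.

Now $\Sigma=\Sigma_0+g^*g^{*\top}$ has spectrum in $[1-o_P(1),\,1+\kappa+o_P(1)]$. By the Sherman–Morrison formula, the regression of $y$ on $x$ has
$$\sigma^2=\frac1{1+r^2v^\top\Sigma_0v},\qquad\beta=\sigma^2rv.$$
In particular, $\beta$ is exactly sparse.

Put $q_h=r^2(\Lambda^2+\sum_\alpha\gamma_{\alpha,h}^2)$. Then $q_h\to0$, and (5) gives $q_1-q_0=r^2\theta^2$. Under prior $h$,
$$\sigma^2=\frac1{1+q_h}+O_P(r^2/\sqrt k),\qquad\|\beta\|^2=\frac{q_h}{(1+q_h)^2}+O_P(r^2/\sqrt k).$$
Since $k\ge\sqrt p$, we have $\theta^2\sqrt k\ge\tau^2\min(n^{1/4},p/n)\to\infty$. So both $\sigma^2$ and $\|\beta\|^2$ are separated by $(1+o(1))r^2\theta^2$, with fluctuations of smaller order.

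If $\hat\beta$ is rate-optimal, then $\|\hat\beta\|=O_P(\sqrt{k\ell/n})$ under both priors. Applying (8) to the direction of $\hat\beta$ gives
$$\frac{|\hat\beta^\top\beta|}{r^2\theta^2}=O_P\Big(\tau^{-3}\sqrt\ell\,\max\big\{\sqrt{k/p},\ n/p\big\}\Big)=o_P(1).$$
Therefore $\|\hat\beta-\beta\|^2=\|\hat\beta\|^2+\|\beta\|^2+o_P(r^2\theta^2)$. The two-prior argument applies to the loss, with the statistic $\|\hat\beta\|^2$.

**The separation $\tau^2\min(k,\sqrt p)/n$.** This is the classical construction; see [4, 15]. Let $k'=\min(k,\sqrt p)$, and take $y\sim N(0,1)$ and $x=yg+N(0,I)$. Under prior 0, let $g=0$. Under prior 1, let the $g_j$ be independent, equal to each of $\pm\tau/\sqrt n$ with probability $k'/(2p)$, and zero otherwise.

Given $Y$ with $\|Y\|^2\le2n$, the columns of $X$ are independent, and
$$1+\chi^2=\Big\{1+(k'/p)^2\big(\cosh(\tau^2\|Y\|^2/n)-1\big)\Big\}^p\to1.$$
Here $\sigma^2=1/(1+\|g\|^2)$ and $\beta=\sigma^2g$. Under prior 1, $\|g\|^2=(1+o_P(1))\tau^2k'/n$.

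The likelihood ratio of a column given $g_j\ne0$ has bounded second moment. So the argument for (8) gives $\mathbb E|s^\top g|\lesssim\tau k'/\sqrt{np}$. Consequently,
$$\hat\beta^\top\beta=O_P\big((\tau k'/n)\sqrt{k\ell/p}\big)=o_P(\tau^2k'/n).$$
This gives the second separation for both targets and proves (a) and (c).

### Part (b)

Use either pair of priors above with $p-1$ covariates. Adjoin $x_0=(y+z_0)/\sqrt2$ as the first covariate, where $z_0\sim N(0,1)$ is independent. This is the same randomization under both priors, so the laws of the data remain indistinguishable. We have
$$\mathbb E(y\mid x_0,x)=\frac{\sqrt2\,\sigma^2}{1+\sigma^2}\,x_0+\frac{x^\top\beta}{1+\sigma^2},\qquad\mathbb E(x_0\mid x)=\frac{x^\top\beta}{\sqrt2}.\tag{11}$$
So the new regression vector and the first precision column are both $(2k+1)$-sparse.

Also $\operatorname{Var}x_0=1$, $\|\operatorname{Cov}(x,x_0)\|=o_P(1)$, and the new noise variance is at most one. The constraints on the spectrum and the noise therefore hold with probability tending to one. Since $\sigma^2\to1$, the coefficient of $x_0$ inherits the separation of $\sigma^2$, up to a constant. This proves (b).

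### Part (d)

Use only $p'=\lceil n/\tau^4\rceil$ covariates together with $x_0$. The remaining covariates are independent standard Gaussians with coefficient zero.

Apply Proposition 5 in dimension $p'$ with $E_s=\{0\}$. Let $K=\operatorname{diag}(\lambda_\alpha-1)$ for $D+3$ fixed points $\lambda_\alpha\in[1,1+\kappa]$. Choose weights such that $\sum_\alpha a_\alpha P(\lambda_\alpha)=P'(0)$ for polynomials of degree at most $D+2$. Define $\gamma_{\alpha,h}$ as before, and let $c_h=(\tau\gamma_{\alpha,h}\lambda_\alpha)_\alpha$.

The moments match, because $\lambda^2(\lambda-1)^j$ has zero derivative at 0. The regression of $y$ on $x$ has $\beta=\sigma^2U(I+KU^\top U)^{-1}c_h$. Thus $\|\beta\|_\infty\le1/\sqrt{p'}$ with probability tending to one. Moreover,
$$\sigma^{-2}=1+\tau^2\sum_\alpha\gamma_{\alpha,h}^2\lambda_\alpha+o_P(\tau^2).$$
Since $\sum_\alpha a_\alpha\lambda_\alpha=1$, the two values of $\sigma^2$ are separated by order $\tau^2$.

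Adjoin $x_0$ as in part (b), and define a new response
$$y^*=\rho y+x^\top b+z_1/2,\qquad\rho=\frac{\tau^2k}{\sqrt{np'}},\qquad b_j=\frac{\tau I_j\zeta_j}{\sqrt n}.$$
Here $z_1$ is fresh standard Gaussian noise. The vector $b$ is drawn once, with independent $I_j\sim\mathrm{Bernoulli}(k/p')$ and $\zeta_j\sim N(0,1)$. The two laws of $(x_0,x,y^*)$ remain indistinguishable.

By (11), the coefficient of $x_0$ is separated by order $\rho\tau^2\asymp\tau^6k/n$. The noise variance lies in $[1/4,1]$. The coefficient of $x_j$ is
$$\frac\tau{\sqrt n}(I_j\zeta_j+\mu_j),\qquad|\mu_j|\le\tau k/p',$$
where $\mu_j$ is a function of $U$.

Given $U$, we have $\mathbb E(I_j\zeta_j+\mu_j)^i=(k/p')(\mathbb E\zeta_j^i+O(\tau))$ for $1\le i\le q$. By Lemma 6, there is a bounded variable with the same first $q$ moments that vanishes with probability at least $1-k/p'$. Replace the variables $I_j\zeta_j+\mu_j$ by such variables, one at a time.

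To bound the cost, condition on $U$, the design and the other coefficients. Outside a negligible event, the $j$th column of $X$ has norm $O(\sqrt n)$. We are then comparing two Gaussian location mixtures whose standardized means are $s$ times the two variables, with $s\lesssim\tau$.

Let $\Delta_i$ be the difference of their $i$th moments, so that $|\Delta_i|\le C^i\sqrt{i!}$. The squared $L^2$ distance of the likelihood ratios is
$$\sum_{i>q}\frac{s^{2i}\Delta_i^2}{i!}\lesssim\tau^{2q}.$$
The total cost of all replacements is $O(p\tau^q)=o(1)$.

The resulting regression vector is $(2k+1)$-sparse with probability tending to one, and its first coefficient is unchanged. Since $\tau^6\gg n^{-\eta}$, this proves (d) and completes the proof of Theorem 2. ∎
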